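\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\av}{\mathbb{E}}
\newenvironment{pf}{\noindent\emph{Proof:} }{\hfill$\Box$\medskip}

\title{Asymptotic Completeness for Many-Electron Atoms\\ in Rotating and Time-Periodic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ quantum particles in 3 dimensions which repel each other and interact with a fixed center through a time-periodic potential, for instance a uniformly rotating one. For smooth short-range potentials we prove that the wave operators exist and are complete. This holds for every $N$, every strength and every frequency, with no assumption on the spectra of the subsystems. For smooth potentials with Coulomb tails we prove that the kinetic energy cannot escape to infinity, and that every state which is not bound emits a particle with nonzero momentum.
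\end{abstract}

\section{Introduction}

The subject of this paper is the long-time behavior of systems described by time-dependent Schr\"odinger operators on $L^2(\R^{3N})$,
\begin{equation}\label{Ham}
H(t)=\sum_{j=1}^N\Big(\tfrac12p_j^2+V_j(\omega t,x_j)\Big)+\sum_{i<j}W_{ij}(x_i-x_j),
\end{equation}
where $V_j$ is $2\pi$-periodic in its first argument and $W_{ij}$ is repulsive. We call the particles electrons and the center the nucleus. One example is a potential $V(\mathcal R(t)^{-1}x)$, with $\mathcal R(t)$ the rotation by $\omega t$ about a fixed axis. Another is an atom with a fixed nucleus in a periodic electric field of mean zero. A translation and a boost remove the field and leave the potential $V(x-y(t))$ with $y$ periodic. For circular polarization $y(t)=\mathcal R(t)y_0$.

Asymptotic completeness is the statement that every state is, for large times, a superposition of states in which some electrons are bound to the nucleus and the others move freely. For $N=1$ it goes back to Yajima \cite{Yaj} and Howland \cite{How}. Rotating potentials were treated by Enss, Kostrykin and Schrader \cite{EKS}. For time-independent many-body systems it is due to Lavine \cite{Lav} when all forces are repulsive, and to Sigal and Soffer \cite{SS}, Graf \cite{Graf} and Derezi\'nski \cite{Der} in general.

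For time-periodic many-body systems much less is known. There are three-body results under additional assumptions \cite{Kor,Nak}, and results for electric fields of nonzero mean \cite{Ada}. M{\o}ller and Skibsted \cite{MS} developed the spectral theory, and Skibsted \cite{Ski} recently studied the subspace of states of finite asymptotic energy. Completeness has remained open because the energy is not conserved. The propagation estimates of the time-independent theory need a bound on the momenta, while an electron might be ejected, scattered back by the others and ejected again with ever larger speed.

We solve this problem for the operators (\ref{Ham}) with smooth short-range potentials and any $N$ (Theorem \ref{Complete}). The bound on the energy (Theorem \ref{Energy}) and the characterization of bound states (Theorem \ref{Slow}) also allow Coulomb tails. Attractive pair forces and a nucleus of finite mass are not covered.

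One of our tools is a variant of the idea used by Correggi and Dell'Antonio \cite{CD}, after \cite{EKS}. In the frame which turns with a rotating potential, the dynamics has the time-independent generator
\begin{equation}\label{Rot}
K=H(0)-\omega J,
\end{equation}
with $J$ the angular momentum. Every periodic potential becomes a rotating one if its phase is made a coordinate, as in \cite{How,Yaj}. We use $K$ for the states which emit no electron with nonzero momentum. For such a state $K$ reduces at large times to the generator of a smaller atom, and it can only take the eigenvalues of that generator. These form a countable set, so the state is bound.

Since $K$ does not control the kinetic energy, the argument also needs a bound on collisions which holds uniformly in the energy. We start from Lavine's observable for repulsive forces and make it bounded by saturating each relative momentum at a large level $u$. The loss of positivity is only $O(1/u)$, because a fast collision transfers little momentum. A regularization at high momenta appears for one particle in \cite{Yok}. The cutoffs at distance $t^\kappa$ are suggested by \cite{Der}, and the last step follows the scheme of Deift and Simon \cite{DS}.

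\section{The Driven Atom}

\subsection{The Hamiltonian}

We write $\jb x=(1+|x|^2)^{1/2}$, $x_{ij}=x_i-x_j$, $q_{ij}=p_i-p_j$ and $T=2\pi/\omega$. All potentials are real. The functions $V_j(\theta,x)$ and all their $x$-derivatives are continuous. The functions $W_{ij}=W_{ji}$ are smooth and radial, and
\[
x\cdot\nabla W_{ij}(x)\le0,\qquad |\partial_x^\alpha V_j|+|\partial_x^\alpha W_{ij}|\le C_\alpha\jb x^{-\mu-|\alpha|}.
\]
We always assume one of the following:
\begin{itemize}
\item[(S)] (short range) $\mu>1$;
\item[(C)] (Coulomb tails) $\mu=1$ and $|\nabla W_{ij}(x)|\ge c|x|^{-2}$ for large $|x|$.
\end{itemize}
Fix $\varepsilon\in(0,1]$ and $\kappa\in(3/4,1)$. In case (S) we also require $\varepsilon\le\mu-1$ and $\kappa\mu>1$.

The propagator $U(t,s)$ is given by the Dyson series and preserves the Schwartz space. We put $U(t)=U(t,0)$ and $\psi(t)=U(t)\psi$. A \emph{bound state} is an element of the closed span of the eigenvectors of $U(T)$. Its orbit is precompact. For $C\subset\{1,\dots,N\}$ we denote by $H_C(t)$, $U_C(t)$ and $P_C$ the Hamiltonian, the propagator and the projection on the bound states of the atom with electrons in $C$. We set $P_\emptyset=1$.

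The symbol classes $S(w)$ and the corresponding operator classes $[w]$ are defined in the Appendix, and Proposition \ref{Calc} is used throughout. The force between two electrons is measured by
\[
f_{ij}=|\nabla W_{ij}(x_{ij})|+\jb{x_{ij}}^{-3-\varepsilon}.
\]
In both cases $f_{ij}$ is a weight, $f_{ij}\lesssim\jb{x_{ij}}^{-2}$ and $\nabla W_{ij}\in S(f_{ij})$. In case (S) this is because the second and higher derivatives of $W_{ij}$ are $O(\jb x^{-3-\varepsilon})$. In case (C), $f_{ij}$ is comparable to $\jb{x_{ij}}^{-2}$.

\subsection{The Rotating Frame}

On $L^2(S^1\times\R^{3N})$, with normalized measure on $S^1$, the potential $V_j(\theta+\omega t,x_j)$ rotates uniformly in $\theta$. The generator (\ref{Rot}) becomes
\[
K=H(\theta/\omega)-\omega J,\qquad J=i\partial_\theta .
\]
It is self-adjoint, being a bounded perturbation of a Fourier multiplier. We define $K_C$ on $L^2(S^1\times\R^{3|C|})$ in the same way.

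\begin{pro}\label{Lift}
Let $\Psi(\theta)=\psi(\theta/\omega)$ for $0\le\theta<2\pi$, and $\Psi(t)=e^{-itK}\Psi$. For every bounded operator $B$ on $L^2(\R^{3N})$,
\[
(\Psi(t),B\Psi(t))=\frac1T\int_0^T(\psi(t+s),B\psi(t+s))\,ds .
\]
If $\psi$ is orthogonal to the bound states, the spectral measure of $K$ in $\Psi$ is continuous.
\end{pro}

\begin{pf}
We have
\[
(e^{-itK}\Psi)(\theta)=U(\theta/\omega,\theta/\omega-t)\Psi(\theta-\omega t)=\psi(t+s),
\]
where $s\in[0,T)$ and $s\equiv\theta/\omega-t$ modulo $T$. This gives the formula. For $t=T$ it shows that the isometry $\psi\mapsto\Psi$ intertwines $U(T)$ and $e^{-iTK}$.
\end{pf}

\section{The Collision Estimate}

\subsection{The Observable}

In this Section constants do not depend on $t$, on the parameter $u\ge1$ or on the $C^1$ function $R=R(t)\ge1$. Put
\[
\lambda(p)=\jb{p/u}^{-1/2},\qquad v(p)=p\lambda(p),\qquad h(p)=p\lambda(p)^2 .
\]
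Then $\lambda$, $h/u$ and the Jacobians $h'$, $v'$ belong to $S(1)$, and
\begin{equation}\label{Id}
\lambda^{-1}=\lambda^3+u^{-2}h\cdot v .
\end{equation}
Let $m$ be the convex function of Lemma \ref{Convex}. The region near the nucleus is suppressed by the factors
\[
s_j=\Big(1+\frac R{\jb{x_j}}\Big)^{-1},\qquad
s_{ij}=\Big(1+\frac R{\jb{x_i}}+\frac R{\jb{x_j}}\Big)^{-1}.
\]
We have $\frac12\min(s_i,s_j)\le s_{ij}\le\min(s_i,s_j)$ and $s_j/\jb{x_j}\le1/R$. Moreover
\begin{equation}\label{Ds}
\nabla_is_{ij}=\frac{Rs_{ij}^2\,x_i}{\jb{x_i}^3}\in S\Big(\frac{s_{ij}}{\jb{x_i}}\Big),\qquad
\partial_ts_{ij}=-\dot R\,s_{ij}^2\Big(\frac1{\jb{x_i}}+\frac1{\jb{x_j}}\Big),
\end{equation}
and similarly for $s_j$. In particular all $x$-derivatives of $s_j$ and $s_{ij}$ are $O(1/R)$. With $\re\,B=(B+B^*)/2$, we set
\begin{align*}
a_{ij}&=\lambda(q_{ij})\,\re\big(\nabla m(x_{ij})\cdot q_{ij}\big)\,\lambda(q_{ij}),\\
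a_j&=\lambda(p_j)\,\re\big(\nabla m(x_j)\cdot p_j\big)\,\lambda(p_j),\\
b_j&=\lambda(p_j)\,\re\big(s_j^2\,\nabla m(x_j)\cdot p_j\big)\,\lambda(p_j).
\end{align*}
The observable is
\begin{equation}\label{Obs}
A(t)=\sum_{i<j}s_{ij}(a_{ij}-a_i-a_j)s_{ij}+\Gamma\sum_jb_j ,
\end{equation}
where the constant $\Gamma$ is chosen below. The subtraction of $a_i+a_j$ removes the leading part of $a_{ij}$ when one electron is slow and near the nucleus and the other is far away. Since
\[
a_{ij}-\nabla m(x_{ij})\cdot h(q_{ij})\in[\jb{x_{ij}}^{-1}],
\]
and likewise for $a_j$ and $b_j$, we have $\|A(t)\|\le Cu$.

With $\rho_j=Rs_j^3\jb{x_j}^{-2}$, the operators which $A$ controls are
\begin{gather*}
X_j=\rho_j^{1/2}v(p_j),\qquad
Y_{ij}=s_{ij}\jb{x_{ij}}^{-(1+\varepsilon)/2}v(q_{ij}),\\
Z_{ij}=s_{ij}f_{ij}^{1/2},\qquad
Z^0_{ij}=s_{ij}\jb{x_{ij}}^{-(3+\varepsilon)/2}.
\end{gather*}
For a Schwartz function $\psi$ we write
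\[
\X=\sum_j\|X_j\psi\|^2,\qquad
\Y=\sum_{i<j}\big(\|Y_{ij}\psi\|^2+\|Z_{ij}\psi\|^2\big),\qquad
e=\Big(\frac1{R^2}+\frac{\dot R^2}R\Big)\|\psi\|^2 .
\]
We denote by $\Y^0$ the sum $\Y$ with $Z^0_{ij}$ in place of $Z_{ij}$.

\begin{teo}\label{Coll}
There is $\Gamma$ such that, for all sufficiently large $u$,
\[
\frac d{dt}\big(\psi(t),A(t)\psi(t)\big)\ge c\,(\X+\Y)-Ce ,
\]
where the right side is evaluated at $\psi(t)$.
\end{teo}

\begin{pf}
We have $f_{ij}\lesssim|\nabla W_{ij}||\nabla m(x_{ij})|+\jb{x_{ij}}^{-3-\varepsilon}$. By Lemmas \ref{Free} and \ref{Force} below, the derivative is therefore at least
\[
c(\X+\Y)-Cu^{-1}\Y-C(e\Y)^{1/2}-Ce .
\]
For large $u$ the two middle terms are absorbed by the others.
\end{pf}

Integrating in time and using density, we obtain the following bounds.

\begin{cor}\label{Int}
Fix a large $u$. For every $\psi\in L^2(\R^{3N})$,
\begin{align*}
\int_1^\infty(\X+\Y)\,dt&\le C\|\psi\|^2&&\text{if }R=t^\kappa,\\
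\frac1n\int_n^{2n}(\X+\Y)\,dt&\le C\Big(\frac1n+\frac1{r^2}\Big)\|\psi\|^2&&\text{if $R=r$ is constant}.
\end{align*}
\end{cor}

\subsection{The Heisenberg Derivative}

Let $D_0=\partial_t+i[\frac12\sum_jp_j^2,\,\cdot\,]$.

\begin{lem}\label{Free}
There is $\Gamma$, independent of $u$, such that
\[
(\psi,D_0A\,\psi)\ge c(\X+\Y^0)-Ce .
\]
\end{lem}

\begin{pf}
Fix a pair $i,j$ and write $s=s_{ij}$ and $B=a_{ij}-a_i-a_j$. Then
\[
D_0(sBs)=s(D_0B)s+2\,\re\big((D_0s)Bs\big).
\]

\emph{The pair term.} With $q=q_{ij}$ and $m$ evaluated at $x_{ij}$, we have exactly
\[
D_0a_{ij}=\lambda\,(q\cdot m''q-\Delta^2m)\,\lambda .
\]
By Lemma \ref{Convex}, its expectation in $s\psi$ dominates
\[
\|\jb{x_{ij}}^{-(1+\varepsilon)/2}v\,s\psi\|^2+\|\jb{x_{ij}}^{-(3+\varepsilon)/2}\lambda\,s\psi\|^2 .
\]
By (\ref{Id}), $1=\lambda^3\cdot\lambda+u^{-2}\lambda h\cdot v$, so this sum also dominates $\|Z^0_{ij}\psi\|^2$. Since $[v,s]=O(1/R)$,
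\begin{equation}\label{Pair}
(s\psi,D_0a_{ij}\,s\psi)\ge c\big(\|Y_{ij}\psi\|^2+\|Z_{ij}^0\psi\|^2\big)-Ce .
\end{equation}

\emph{The one-body terms.} The radial field $s_j^2\nabla m$ is the gradient of a function $M$, and
\[
D_0b_j=\lambda\big(p_j\cdot M''p_j-\tfrac14\Delta^2M\big)\lambda+\lambda\,\re\big(\partial_t(s_j^2)\nabla m\cdot p_j\big)\lambda .
\]
Here
\[
M''=s_j^2m''+2\rho_j\frac{x_j}{\jb{x_j}}\otimes\nabla m\ge\tfrac12s_j^2m''+c\rho_j .
\]
Indeed $\rho_j\le s_j^2/\jb{x_j}$, so the first term controls the directions orthogonal to $x_j$, and all directions if $|x_j|\le1$. The second term controls the radial direction if $|x_j|\ge1$. Also
\[
|\Delta^2M|\lesssim s_j^2\jb{x_j}^{-3}\le R^{-2},\qquad
|\partial_t(s_j^2)|=2\rho_j\jb{x_j}|\dot R|/R,\qquad \rho_j\jb{x_j}^2\le R .
\]
Put $N_j=\|s_j\,m''(x_j)^{1/2}v(p_j)\psi\|^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{One}
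(\psi,D_0b_j\,\psi)\ge\tfrac12N_j+c\|X_j\psi\|^2-Ce .
\end{equation}
The same commutator formula for $a_j$, with $s\le s_j$ and $[v,s]=O(1/R)$, gives
\begin{equation}\label{Sub}
(s\psi,D_0a_j\,s\psi)\le2N_j+Ce .
\end{equation}

\emph{The derivative of the cutoff.} Write $\lambda_i,v_i$ for $\lambda(p_i),v(p_i)$, and put
\[
\eta=\jb{x_i}/\jb{x_j},\qquad d=\jb{x_i}^{-1}+\jb{x_j}^{-1}+\jb{x_{ij}}^{-1}.
\]
We claim that
\begin{equation}\label{Fact}
\lambda_i^{-1}Bs\in[s]\,v_i+[s\eta]\,v_j+[sd].
\end{equation}
By (\ref{Ds}), $Bs\in\mathrm{Op}(s\beta)+[sd]$, where
\begin{align*}
\beta={}&\nabla m(x_{ij})\cdot\big(h(p_i-p_j)-h(-p_j)\big)-\nabla m(x_i)\cdot h(p_i)\\
&+\big(\nabla m(x_j-x_i)-\nabla m(x_j)\big)\cdot h(p_j).
\end{align*}
By Lemma \ref{Div}, the first two terms lie in $\lambda_iS(1)v_i$. By Lemma \ref{Convex}, the coefficient of the third lies in $S(1)\cap S(\eta)$. By (\ref{Id}),
\[
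\lambda_i^{-1}h(p_j)=\lambda_i^3\lambda_j\,v_j+u^{-2}h(p_j)\,\big(h(p_i)\cdot v_i\big).
\]
Hence $\lambda_i^{-1}\beta\in S(1)v_i+S(\eta)v_j$. Next, $\nabla\lambda^{-1}\in u^{-1}S(1)$ and $\nabla_x(s\beta)\in uS(sd)$, so
\[
\lambda_i^{-1}\mathrm{Op}(s\beta)-\mathrm{Op}(\lambda_i^{-1}s\beta)\in[sd].
\]
Finally $\lambda_i^{-1}[sd]\subset[sd]+[sd]v_i$ by (\ref{Id}). This proves (\ref{Fact}).

Let $\nu=Rs^3\jb{x_i}^{-2}$ and $\chi=\jb{x_i}^{-1}+\jb{x_i}|\dot R|/R$. By (\ref{Ds}), $D_0s$ is the sum of an operator in
\[
\big(v_i\,[\nu/s]+[\chi\nu/s]\big)\lambda_i^{-1}
\]
and of the analogous one with $i$ and $j$ exchanged. By (\ref{Fact}), the contribution of the first to $(\psi,(D_0s)Bs\psi)$ is bounded by a constant times
\[
\big(\|\nu^{1/2}v_i\psi\|+\|\nu^{1/2}\chi\psi\|\big)
\big(\|\nu^{1/2}v_i\psi\|+\|\nu^{1/2}\eta v_j\psi\|+\|\nu^{1/2}d\,\psi\|\big).
\]
Now $\nu\le\rho_i$, $\nu\eta^2\le\rho_j$ and $\nu\chi^2\lesssim R^{-2}+\dot R^2/R$. Since $\nu\le s^2/\jb{x_i}$, for every $\delta>0$ we also have
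\[
\nu d^2\le\delta s^2\jb{x_{ij}}^{-4}+C_\delta R^{-2}.
\]
Therefore, with $C_1$ independent of $\delta$,
\begin{equation}\label{Cut}
|(\psi,(D_0s)Bs\psi)|\le C_1\X+\delta\Y^0+C_\delta e .
\end{equation}
Choose $\delta$ so small that the terms $\delta\Y^0$ are absorbed by (\ref{Pair}). Then choose $\Gamma$ so large that (\ref{One}) absorbs (\ref{Sub}) and the terms $C_1\X$.
\end{pf}

\begin{lem}\label{Force}
Let $\mathcal V$ be the total potential in (\ref{Ham}). Then
\[
(\psi,i[\mathcal V,A]\psi)\ge2\sum_{k<l}\big(\psi,s_{kl}^2|\nabla W_{kl}||\nabla m(x_{kl})|\psi\big)-Cu^{-1}\Y-C(e\Y)^{1/2}-Ce .
\]
\end{lem}

\begin{pf}
We have $A=\mathrm{Op}(\alpha+\alpha_1)$, where
\begin{gather*}
\alpha=\sum_{i<j}s_{ij}^2\nabla m(x_{ij})\cdot h(q_{ij})+\sum_jc_j\nabla m(x_j)\cdot h(p_j),\\
c_j=\Gamma s_j^2-\sum_{i\ne j}s_{ij}^2 .
\end{gather*}
The correction $\alpha_1$ is a sum of symbols in $S(s_{ij}^2)$ involving only the momenta $p_i,p_j$, and of symbols in $S(s_j^2)$ involving only $p_j$. Thus $\nabla_{p_k}\alpha\in S(s_k^2)$ and $\nabla_{p_k}\alpha_1\in u^{-1}S(s_k^2)$. It follows that
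\[
[V_k,A]\in[s_k^2\jb{x_k}^{-2}],
\]
which is $O(R^{-2})$.

Fix $k<l$ and put $F=-\nabla W_{kl}(x_{kl})$, $f=f_{kl}$, $s=s_{kl}$. Then
\[
i[W_{kl},A]\in\mathrm{Op}\big(F\cdot(\nabla_{p_k}-\nabla_{p_l})\alpha\big)+u^{-1}[(s_k^2+s_l^2)f].
\]
Let $\iota(x)\in S(1)$ take values in $[0,1]$. We take it equal to 1 where the ratio $\jb{x_{kl}}/(\jb{x_k}+\jb{x_l})$ is at most $1/8$, and to 0 where it is at least $1/4$. On the support of $1-\iota$ we have $(s_k^2+s_l^2)f\lesssim R^{-2}$. On the support of $\iota$ the functions $s_k,s_l,s$ are comparable. Hence
\begin{equation}\label{Near}
(s_k^2+s_l^2)f\lesssim s^2f+R^{-2},
\end{equation}
and the remainder above contributes $O(u^{-1}\Y+e)$. At a cost $O(e)$ we may also multiply the main symbol by $\iota$. This factor is understood below. The main symbol has three parts, in which we apply Lemma \ref{Div} to $h'$ and use $h'(0)=1$.

\emph{The pair itself} gives
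\[
2s^2F\cdot h'(q_{kl})\nabla m(x_{kl})\in2s^2|F||\nabla m(x_{kl})|+u^{-1}S(s^2f)\,v(q_{kl}).
\]

\emph{A third electron $i$.} Write $n_k=\nabla m(x_{ki})$ and $h'_k=h'(q_{ki})$, and similarly for $l$. The contribution is the scalar product of $F$ with
\begin{align*}
s_{ki}^2h'_kn_k-s_{li}^2h'_ln_l={}&s_{ki}^2(n_k-n_l)+s_{ki}^2(h'_k-1)(n_k-n_l)\\
&+s_{ki}^2(h'_k-h'_l)n_l+(s_{ki}^2-s_{li}^2)h'_ln_l .
\end{align*}
The first term gives a nonnegative function of $x$, because $m$ is convex and $F$ is a nonnegative multiple of $x_{kl}$. We have $n_k-n_l\in S(\jb{x_{kl}}/\jb{x_{ki}})$ and $s_{ki}-s_{li}\in S(\jb{x_{kl}}/R)$. Also $\jb{x_{kl}}f\lesssim f^{1/2}$. So the other three terms give symbols in
\begin{equation}\label{Three}
u^{-1}S\big(sf^{1/2}s_{ki}\jb{x_{ki}}^{-1}\big)v(q_{ki}),\qquad
u^{-1}S(s^2f)\,v(q_{kl}),\qquad S(sf^{1/2}/R).
\end{equation}

\emph{The one-body terms} give the scalar product of $F$ with
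\[
c_k\big(h'(p_k)-h'(p_l)\big)\nabla m(x_k)+h'(p_l)\big(c_k\nabla m(x_k)-c_l\nabla m(x_l)\big).
\]
The first term gives a symbol of the second kind in (\ref{Three}). The second gives one of the third kind, because $c_k-c_l\in S(s\jb{x_{kl}}/R)$, $\nabla m(x_k)-\nabla m(x_l)\in S(\jb{x_{kl}}/\jb{x_l})$ and $s_l/\jb{x_l}\le1/R$.

Since $f^{1/2}\lesssim\jb{x_{kl}}^{-1}$ and $\varepsilon\le1$, the three kinds of symbols have expectations bounded by constants times
\[
u^{-1}\|Z_{kl}\psi\|\|Y_{ki}\psi\|,\qquad u^{-1}\|Z_{kl}\psi\|\|Y_{kl}\psi\|,\qquad R^{-1}\|Z_{kl}\psi\|\|\psi\| .
\]
Summing over $k<l$ proves the Lemma.
\end{pf}

\section{The Escaping Electrons}

From now on $u$ is fixed, and $R=t^\kappa$ unless stated otherwise. We call an operator function $L(t)$ \emph{smooth} for a dynamics if
\[
\int_1^\infty\|L(t)\psi(t)\|^2dt\le C\|\psi\|^2\qquad\text{for all }\psi .
\]
By Corollary \ref{Int}, $X_j,Y_{ij},Z_{ij},Z^0_{ij}$ are smooth. So are the scalars $R^{-a}$ with $2a\kappa>1$.

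Choose a smooth function $\zeta:\R^3\to[0,1]$ which vanishes for $|y|\le1$ and equals 1 for $|y|\ge2$. An escaping electron is detected by
\[
G_j^{c,\Lambda}(t)=\zeta\Big(\frac{x_j}{cR}\Big)\zeta\Big(\frac{p_j}\Lambda\Big)\zeta\Big(\frac{x_j}{cR}\Big),\qquad G_j^c=G_j^{c,c}.
\]
These operators lie between 0 and 1. Since the cutoffs commute up to $O(1/R)$,
\begin{equation}\label{Abs}
\zeta(p_j/\delta)\zeta(x_j/r)=\zeta(p_j/\delta)\zeta(x_j/r)\,G_j^{c,\delta/2}+O(1/R)\qquad\text{if }r\ge2cR .
\end{equation}

\begin{lem}\label{DG}
Fix $c>0$ and let $G=G_j^{c,\Lambda}$. Then $[V_j,G]=O(R^{-2})$ and $[W_{jl},G]\in[s_{jl}^2f_{jl}+R^{-2}]$. Moreover $D_0G$ is a finite sum of terms $L^*O(1)L'$ with $L,L'\in\{X_j,R^{-1}\}$. All bounds are uniform in $\Lambda\ge c$.
\end{lem}

\begin{pf}
Let $\zeta_x=\zeta(x_j/cR)$, which belongs to $S(s_j^2)$. The first two claims follow from this, from $\nabla V_j\in S(\jb{x_j}^{-2})$ and from (\ref{Near}). Next,
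\[
D_0G=2\,\re\big((D_0\zeta_x)\zeta(p_j/\Lambda)\zeta_x\big).
\]
The operator $D_0\zeta_x$ is of first order, with coefficients in $S(\rho_j)$ whose gradients are in $S(\rho_j/R)$. The function $\zeta(p/\Lambda)$ vanishes for $|p|\le c$, and $|v|^2$ is comparable to $|p|$ at infinity. Hence $\zeta(p/\Lambda)$ and $p\,\zeta(p/\Lambda)$ are sums of products of two components of $v$ with a symbol in $S(1)$. Moving one factor $v$ to the left and the other to the right, we get
\[
D_0G\in v[\rho_j]v+[\rho_j/R]v+v[\rho_j/R]+[\rho_j/R].
\]
Since $\rho_j\le1/R$, this has the required form.
\end{pf}

For a normalized $\psi$ put $\|B\|_n^2=n^{-1}\int_n^{2n}\|B\psi(t)\|^2dt$. The next Lemma treats the region inside the radius $t^\kappa$.

\begin{lem}\label{Dyad}
There are constants $C_\delta$, tending to 0 as $\delta\to\infty$, such that for $1\le r\le r'=2^kr$ and $n\ge1$,
\begin{gather*}
\big\|\zeta(p_j/\delta)\big(\zeta(x_j/r)-\zeta(x_j/r')\big)\big\|_n\le C_\delta\big(r^{-1/2}+(r'/n)^{1/2}\big),\\
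\big\|\zeta(p_j/\delta)\big(1-\zeta(x_j)\big)\big\|_n\le C_\delta .
\end{gather*}
\end{lem}

\begin{pf}
We can write $\zeta(p/\delta)=g\cdot v$, with $g$ of size $C_\delta$ in $S(1)$. Take the constant scale $R=r$. The function $\zeta(x_j/r)-\zeta(x_j/2r)$ belongs to $S((r\rho_j)^{1/2})$, and its commutator with $\zeta(p_j/\delta)$ is $O(1/\delta r)$. By Corollary \ref{Int}, the case $k=1$ is bounded by
\[
C_\delta\big(r^{1/2}\|X_j\|_n+r^{-1}\big)\lesssim C_\delta\big((r/n)^{1/2}+r^{-1/2}\big).
\]
Summing over dyadic scales gives the first inequality. The second follows in the same way with $R=1$.
\end{pf}

\begin{teo}\label{Energy}
Assume (S) or (C). For every $\psi\in L^2(\R^{3N})$,
\[
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\frac1n\int_n^{2n}\big\|1_{\{|p|>\Lambda\}}\psi(t)\big\|^2dt=0 .
\]
\end{teo}

\begin{pf}
By Lemma \ref{DG}, the time derivative of $(\psi(t),G_j^{1,\Lambda}\psi(t))$ is bounded by an integrable function independent of $\Lambda\ge1$. At each fixed time this expectation tends to 0 as $\Lambda\to\infty$. It therefore tends to 0 uniformly in $t\ge1$. Let $r'$ be the power of 2 in $[2(2n)^\kappa,4(2n)^\kappa)$. By (\ref{Abs}),
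\[
\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\|\zeta(p_j/\Lambda)\zeta(x_j/r')\|_n=0 .
\]
By Lemma \ref{Dyad}, $\|\zeta(p_j/\Lambda)(1-\zeta(x_j/r'))\|_n\lesssim C_\Lambda$. Adding the two bounds and summing over $j$ proves the Theorem.
\end{pf}

\section{The Slow States}

We call $\psi$ \emph{slow} if $G_j^c(t)\psi(t)\to0$ as $t\to\infty$, for all $j$ and all $c>0$. Bound states are slow, because their orbits are precompact. The converse is proved in the rotating frame.

\begin{teo}\label{Slow}
Assume (S) or (C). Every slow state is a bound state.
\end{teo}

\begin{pf}
Otherwise there is a normalized slow state $\psi$ orthogonal to the bound states. Let $\Psi$ be as in Proposition \ref{Lift}. Limits in the integers $n$ and $r$ are taken along a fixed free ultrafilter. For bounded operators on $L^2(S^1\times\R^{3N})$ define
\[
\av(B)=\lim_n\frac1n\int_n^{2n}(\Psi(t),B\Psi(t))\,dt,\qquad \|B\|_*^2=\av(B^*B).
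\]
Then $\av$ is positive, $\av(1)=1$ and $\av(e^{i\tau K}B)=\av(Be^{i\tau K})$. If $B$ does not involve $\theta$, then $\|B\|_*=\lim_n\|B\|_n$.

Fix $C\subset\{1,\dots,N\}$ and put $\Theta_r=\prod_{j\notin C}\zeta(x_j/r)$. The formula
\[
\mathrm{Tr}(\gamma_C\B)=\lim_r\av(\B\,\Theta_r)
\]
defines a positive functional on the compact operators $\B$ of $L^2(S^1\times\R^{3|C|})$, hence a trace class operator $\gamma_C\ge0$. It describes the electrons in $C$ when the others are far away. Lemma \ref{Frame} below gives
\begin{equation}\label{Gam}
\mathrm{Tr}(\gamma_Ce^{i\tau K_C}\B)=\lim_r\av(e^{i\tau K}\B\,\Theta_r).
\end{equation}
Taking adjoints gives the same identity with the exponentials on the right. The invariance of $\av$ now shows that $\gamma_C$ commutes with $e^{i\tau K_C}$.

Suppose $\gamma_C\ne0$. An eigenspace of $\gamma_C$ with positive eigenvalue has finite dimension, so it contains an eigenvector of $K_C$. Let $E$ be its eigenvalue for $K_C$ and $\B$ the projection on it. Averaging (\ref{Gam}) over $\tau=0,T,\dots,(k-1)T$, we find
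\[
0<\mathrm{Tr}(\gamma_C\B)\le\Big\|\frac1k\sum_{l=0}^{k-1}e^{-ilT(K-E)}\Psi\Big\| .
\]
The right side tends to 0 as $k\to\infty$, because the spectral measure of $\Psi$ is continuous. Hence $\gamma_C=0$.

Now let $r_1$ be a power of 2, and put
\begin{gather*}
\Xi=\prod_{i\in C}\big(1-\zeta(x_i/r_1)\big),\qquad g=\prod_{i\in C}\big(1-\zeta(p_i/\Lambda)\big),\\
\Phi=\prod_{j\notin C}\big(1-\zeta(p_j)\big).
\end{gather*}
We claim that $\lim_r\|\Xi\Theta_r\|_*=0$. We split $\Xi\Theta_r$ into three parts.

The operator $1_{\{|J|\le\Lambda'\}}g\,\Xi$ is compact, so its contribution vanishes because $\gamma_C=0$. By Lemma \ref{Dyad}, $\|(1-g)\Xi\Theta_r\|_*\lesssim C_\Lambda$. In the remaining part $1_{\{|J|>\Lambda'\}}g\,\Xi\Theta_r$ we may insert $\Phi$ to the left of $\Theta_r$, by (\ref{Far}) below. The operator $g\,\Xi\Phi\Theta_r$ commutes with $J$ and cuts off all momenta, so $g\,\Xi\Phi\Theta_rH$ is bounded uniformly in $r$. Since $\omega J=H-K$, for every $\Psi'\in\mathcal D(K)$ we get
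\[
\big\|1_{\{|J|>\Lambda'\}}g\,\Xi\Phi\Theta_r\Psi(t)\big\|\le\|\Psi-\Psi'\|+C(\Lambda)\frac{\|K\Psi'\|+\|\Psi'\|}{\Lambda'} .
\]
Letting $\Lambda'\to\infty$, then $\Psi'\to\Psi$, then $\Lambda\to\infty$ proves the claim.

Finally, the restriction of $\av$ to continuous functions of the positions is a probability measure on $(\R^3\cup\{\infty\})^N$. By the claim, it gives no mass to the set where $|x_i|\le r_1$ for $i\in C$ and $x_j=\infty$ for $j\notin C$. Countably many such sets cover the whole space, which is a contradiction.
\end{pf}

\begin{lem}\label{Frame}
Let $\psi$ be slow. With the notation above, for every $\delta>0$, every $\tau\in\R$ and every compact $\B$,
\begin{gather}
\lim_r\|\zeta(p_j/\delta)\zeta(x_j/r)\|_*=0,\qquad \lim_r\|W_{ij}\,\zeta(x_j/r)\|_*=0,\label{Far}\\
\lim_r\big\|(e^{i\tau K}-e^{i\tau K_C})\B\,\Theta_r\big\|_*=0 .\label{Red}
\end{gather}
\end{lem}

\begin{pf}
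For large $n$ choose $r'=2^kr$ in $[\delta(2n)^\kappa,2\delta(2n)^\kappa)$. Since $\psi$ is slow, (\ref{Abs}) with $c=\delta/2$ gives $\|\zeta(p_j/\delta)\zeta(x_j/r')\|_n\to0$. Together with Lemma \ref{Dyad}, this bounds the first expression in (\ref{Far}) by $C_\delta r^{-1/2}$.

Corollary \ref{Int} with $R=r$ gives $\|s_{ij}\jb{x_{ij}}^{-2}\|_*\lesssim1/r$. Where $|x_j|\ge r$ and $|x_{ij}|\le r^{1/4}$, the factor $s_{ij}$ is bounded below for large $r$. Where $|x_{ij}|>r^{1/4}$ we have $|W_{ij}|\lesssim r^{-1/4}$. So the second expression in (\ref{Far}) is $O(r^{-1/4})$.

To prove (\ref{Red}), let $\Phi_\delta=\prod_{j\notin C}(1-\zeta(p_j/\delta))$. By (\ref{Far}), $\|(1-\Phi_\delta)\Theta_r\|_*\to0$, so we may replace $\Theta_r$ by $\Phi_\delta\Theta_r$. Duhamel's formula gives
\[
(e^{i\tau K}-e^{i\tau K_C})\B\,\Phi_\delta\Theta_r=i\int_0^\tau e^{i(\tau-s)K}(K-K_C)\,e^{isK_C}\B\,\Phi_\delta\Theta_r\,ds .
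\]
The operator $K-K_C$ consists of the kinetic energies of the electrons outside $C$ and of the potentials which involve them. The kinetic energies contribute $O(\delta^2)$. We have $[\Phi_\delta,\Theta_r]=O(1/r)$, and the operators $e^{isK_C}\B$ form a compact family of compact operators. So the terms $V_j$ with $j\notin C$, and $W_{ij}$ with $i\in C$, $j\notin C$, tend to 0 in norm, uniformly in $s$. The terms $W_{ij}$ with $i,j\notin C$ commute with $e^{isK_C}\B$ and are controlled by (\ref{Far}). The limit in (\ref{Red}) is thus $O(\delta^2)$ for every $\delta$.
\end{pf}

\section{The Wave Operators}

In this Section we assume (S). For $C\subset\{1,\dots,N\}$ let $D$ be its complement, and put
\begin{gather*}
H_D^0=\tfrac12\sum_{j\in D}p_j^2,\qquad H_D^{\rm el}=H_D^0+\sum_{i<j,\ i,j\in D}W_{ij},\\
U_C^0(t)=U_C(t)\otimes e^{-itH_D^0},\qquad \tilde U_C(t)=U_C(t)\otimes e^{-itH_D^{\rm el}} .
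\end{gather*}
We use one known result: the operator
\[
\Omega_D^{\rm el}=\mathop{\rm s\text{-}lim}_{t\to\infty}e^{itH_D^{\rm el}}e^{-itH_D^0}
\]
exists and is unitary. This is asymptotic completeness for time-independent short-range systems \cite{SS,Graf}, combined with the virial theorem, which shows that no repulsive subsystem has bound states. See also \cite{Lav}.

\begin{teo}\label{Complete}
Assume (S). For every $C\subset\{1,\dots,N\}$ the wave operator
\[
\Omega_C=\mathop{\rm s\text{-}lim}_{t\to\infty}U(t)^*\,U_C^0(t)\,(P_C\otimes1)
\]
exists. The ranges are mutually orthogonal, and
\[
L^2(\R^{3N})=\bigoplus_C\mathrm{Ran}\,\Omega_C .
\]
\end{teo}

\begin{pf}
We write $\approx$ when a difference tends to 0 in norm as $t\to\infty$. For $D\neq\emptyset$ let
\[
Q^c(t)=\prod_{j\in D}G_j^c\prod_{i\in C}\big(1-G_i^{c/4}\big).
\]

\emph{Existence.} If $D=\emptyset$ then $\Omega_C=P_C$. Otherwise let $\varphi=b\otimes\phi$, where $b$ is a bound state and the Fourier transform of $\phi$ is smooth and compactly supported in $\{|p_j|>2c,\ j\in D\}$. For varying $c$, such vectors span a dense subspace of $\mathrm{Ran}(P_C\otimes1)$. Then
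\[
U_C^0(t)\varphi\approx Q^cU_C^0(t)\varphi\approx Q^c\tilde U_C(t)(b\otimes\Omega_D^{\rm el}\phi),
\]
and the limit exists by Lemma \ref{Dec} below. For two different sets $C$, some electron stays localized in one channel and leaves every compact set in the other. This gives the orthogonality.

\emph{Completeness.} We use induction on $N$, the case $N=0$ being trivial. Let $\psi$ be orthogonal to all the ranges, and in particular to the bound states. By Theorem \ref{Slow} it suffices to show that $\psi$ is slow. We prove, by downward induction on $|D|\ge1$, that
\begin{equation}\label{Ind}
\prod_{j\in D}G_j^c\,\psi(t)\approx0\qquad\text{for all }c>0 .
\end{equation}
We have $G_j^c=G_j^cG_j^{c'}+O(1/R)$ for $c'\le c/2$. So (\ref{Ind}) for larger sets implies that the left side of (\ref{Ind}) is $\approx Q^c\psi(t)$. For $|D|=N$ the two are equal.

By Lemma \ref{Dec}, $Q^c\psi(t)\approx\tilde U_C(t)\varphi$ for some $\varphi$. Since $|C|<N$, completeness holds for $U_C$. Using also the unitarity of $\Omega_D^{\rm el}$, we find vectors $\varphi_{C'}\in\mathrm{Ran}(P_{C'}\otimes1)$ such that
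\[
Q^c\psi(t)\approx\sum_{C'\subset C}U_{C'}^0(t)\varphi_{C'}\approx U(t)\sum_{C'\subset C}\Omega_{C'}\varphi_{C'} .
\]
Hence $(\psi(t),Q^c\psi(t))\to0$. Since $0\le Q^c\le1$, this gives (\ref{Ind}). The case $|D|=1$ says that $\psi$ is slow.
\end{pf}

\begin{lem}\label{Dec}
For $D\ne\emptyset$, the operators $U(t)^*Q^c\,\tilde U_C(t)$ and their adjoints have strong limits as $t\to\infty$.
\end{lem}

\begin{pf}
The generator $\tilde H$ of $\tilde U_C$ is obtained from $H$ by setting some potentials equal to 0, so it satisfies (S). We take $u$ large enough for both Hamiltonians. Then $X_j,Y_{ij},Z_{ij}^0$ are smooth for both dynamics. So is $Z_{ij}$ when $i,j$ are both in $C$ or both in $D$.

The derivative of $U^*Q^c\tilde U_C$ is $U^*M\tilde U_C$, with
\[
M=\partial_tQ^c+i[\tilde H,Q^c]+i\sum_{j\in D}V_jQ^c+i\sum_{k\in C,\ j\in D}W_{kj}Q^c .
\]
It suffices to write $M$ as a finite sum of terms $L^*O(1)L'$, with $L,L'$ smooth for both dynamics. The Cauchy criterion for both limits then follows from the Cauchy--Schwarz inequality. For the first two terms this is Lemma \ref{DG}, since the factors of $Q^c$ act on different electrons. Also $V_jQ^c=O(R^{-\mu})$, and $\kappa\mu>1$.

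It remains to treat $W_{kj}(1-G_k^{c/4})G_j^c$. Put
\[
\zeta_k=\zeta(4x_k/cR),\qquad \zeta_j=\zeta(x_j/cR),\qquad g=\big(1-\zeta(4p_k/c)\big)\zeta(p_j/c).
\]
Commuting the position cutoffs to the left, we see that this operator belongs to
\[
W_{kj}(1-\zeta_k^2)\zeta_j^2\,\zeta(p_j/c)+W_{kj}\zeta_k^2\zeta_j^2\,g+\big[s_j^2\jb{x_{kj}}^{-1}/R\big].
\]
The first term is $O(R^{-\mu})$, since $|x_{kj}|\ge cR/2$ on the support of its coefficient. For the third, Young's inequality and the argument for (\ref{Near}) give
\[
s_j^2\jb{x_{kj}}^{-1}/R\lesssim s_j^2\jb{x_{kj}}^{-4}+R^{-4/3}\lesssim(Z^0_{kj})^2+R^{-4/3},
\]
and $R^{-2/3}$ is smooth because $\kappa>3/4$.

In the second term, $|q_{kj}|\ge c/2$ on the support of $g$. So $g$ is a sum of products of two components of $v=v(q_{kj})$ with a symbol in $S(1)$. Let $w=s_{kj}^2\jb{x_{kj}}^{-\mu}$. Moving one factor $v$ to the left, we find that this term belongs to
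\[
v[w]v+\big[w\jb{x_{kj}}^{-1}+w/R\big]v .
\]
Since $\mu\ge1+\varepsilon$, it has the required form, with $L\in\{Y_{kj},Z^0_{kj},R^{-1}\}$ and $L'=Y_{kj}$.
\end{pf}

\textbf{Remark.} The case $t\to-\infty$ follows by complex conjugation. If the potentials do not depend on the labels of the electrons, $U(t)$ commutes with permutations, and the results apply to antisymmetric states.

\section{Conclusions and Perspectives}

Theorem \ref{Complete} describes every motion of an atom with screened forces in a rotating or periodic field. A state separates into a Floquet bound state of an ion and a number of free electrons, and no part of it is accelerated indefinitely. No information about resonances or thresholds of the ions is needed. The rotating frame replaces it with the elementary fact that a self-adjoint operator has only countably many eigenvalues.

For Coulomb tails, Theorems \ref{Energy} and \ref{Slow} exclude unbounded acceleration and purely slow escape. They do not give completeness of the modified wave operators. That would require a bound $O(t^{1-\delta})$ on the size of an ion in the field of the electrons which have left, as in \cite{Der}.

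The general time-periodic many-body problem remains open. If the pair forces are attractive, bound pairs can escape and $Z_{ij}$ is no longer smooth. If they depend on time, collisions far from the nucleus can change the energy. In both cases Theorem \ref{Coll} would need a substitute adapted to clusters.

\appendix
\section*{APPENDIX}
\section{The Symbols}

A \emph{weight} is a positive function $w$ of $z=(x,p/u)$ such that
\[
w(z+z')\le C\jb{z'}^Mw(z),
\]
with $C,M$ independent of $t,u,R$. The class $S(w)$ consists of the symbols with
\[
|\partial_x^\alpha\partial_p^\beta a|\le C_{\alpha\beta}\,u^{-|\beta|}\,w .
\]
We write $\mathrm{Op}$ for the quantization which puts $x$ on the left and $p$ on the right, and $[w]=\mathrm{Op}\,S(w)$. Vector and matrix indices are suppressed, so that $[w]v$ denotes a finite sum over the components of $v$. The symbol $O(1)$ denotes a uniformly bounded operator.

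\begin{pro}\label{Calc}
The following hold uniformly in $u\ge1$.
\begin{itemize}
\item[(i)] $[w_1][w_2]\subset[w_1w_2]$, and the elements of $[1]$ are bounded. If $w_1,w_2$ depend only on $x$, every element of $[w_1w_2]$ has the form $w_1O(1)w_2$.
\item[(ii)] If $\nabla_pa\in S(w_1)$ and $\nabla_xb\in S(w_2)$, then
\[
\mathrm{Op}(a)\mathrm{Op}(b)\in\mathrm{Op}(ab-i\nabla_pa\cdot\nabla_xb)+u^{-1}[w_1w_2].
\]
\end{itemize}
\end{pro}

\begin{pf}
This is the standard semiclassical calculus with parameter $1/u$ \cite[Chapter 7]{DSj}. Part (ii) is the composition formula with the Taylor remainder in integral form. For the last claim in (i), replace each weight by its convolution with a Gaussian, which is smooth and comparable to it.
\end{pf}

\begin{lem}\label{Div}
If $g(p)\in S(1)$, then
\[
g(p+q)-g(p)=u^{-1}\lambda(q)\,G(p,q)\cdot v(q)\qquad\text{with }G\in S(1).
\]
\end{lem}

\begin{pf}
With $\xi=q/u$ we have $u^{-1}\lambda(q)v(q)=\xi/\jb\xi$. For $|\xi|\le2$ take $G=u\jb\xi\int_0^1\nabla g(p+sq)\,ds$. For $|\xi|\ge1$ take $G=(g(p+q)-g(p))\,\xi\jb\xi/|\xi|^2$. Join the two choices by a partition of unity in $\xi$.
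\end{pf}

\begin{lem}\label{Convex}
The radial function
\[
m(x)=\int_1^\infty\big(\sqrt{\tau^2+|x|^2}-\tau\big)\,\tau^{-1-\varepsilon}\,d\tau,\qquad x\in\R^3,
\]
satisfies $|\partial^\alpha m|\le C_\alpha\jb x^{1-|\alpha|}$ and
\[
m''\ge c\jb x^{-1-\varepsilon},\qquad -\Delta^2m\ge c\jb x^{-3-\varepsilon},\qquad |\nabla m|\ge c\min(|x|,1).
\]
Moreover $\nabla m(y-z)-\nabla m(y)\in S(1)\cap S(\jb z/\jb y)$.
\end{lem}

\begin{pf}
Let $\sigma=\sqrt{\tau^2+|x|^2}$. Then
\[
\nabla\sigma=x/\sigma,\qquad \sigma''\ge\tau^2\sigma^{-3},\qquad -\Delta^2\sigma=15\,\tau^4\sigma^{-7},
\]
and $|\partial^\alpha\sigma|\le C_\alpha\jb x^{1-|\alpha|}$ for $|\alpha|\ge1$. The upper bounds follow by integration. The bounds on $m''$ and $\Delta^2m$ come from the range $\jb x\le\tau\le2\jb x$, and the bound on $\nabla m$ from the range $1\le\tau\le2$. The last claim is immediate if $\jb z\ge\jb y/4$. Otherwise it follows from the mean value theorem.
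\end{pf}

\end{document}
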